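\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Exact Rejection Sampling for Latin Rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A Latin rectangle can be grown one row at a time, but the result is not uniform, and the classical bounds on permanents are too loose to correct it by rejection. We give an algorithm that returns an exactly uniform $k\times n$ Latin rectangle in expected polynomial time whenever $k\le n-C_0n^{3/4}$, where $C_0$ is an absolute constant. The widest range previously known to us is $k=o(n^{1/3})$. Each row is twisted by the four-cycle count of the graph of unused symbols. This splits the log likelihood ratio into one term per row, and on typical rectangles the terms are negative with a bounded sum. A tangent-plane twist covers all other rectangles. When $(n-k)/n^{3/4}\to\infty$, the acceptance probability tends to one. The dominating constant is then an asymptotic formula for the number of Latin rectangles, and it differs from the Godsil--McKay formula once $k$ is proportional to $n$.
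\end{abstract}

\section{Introduction}\label{s:intro}

A $k\times n$ Latin rectangle is an array whose $k$ rows are permutations of $\{1,\dots,n\}$ and whose columns contain no repeated symbol. Two basic questions about these arrays have long been open except when $k$ is small relative to $n$: how to draw one uniformly, and how many there are. McKay and Wormald (1991) gave an efficient uniform generator for $k=o(n^{1/3})$. Godsil and McKay (1990) found the asymptotic number for $k=o(n^{6/7})$.\footnote{Earlier ranges are due to Erd\H os and Kaplansky (1946), Yamamoto (1951) and Stein (1978). Wormald (2018) announces a wider sublinear range, obtained with Leckey and Liebenau. We claim no novelty for the asymptotic count when $k=o(n)$.}

This paper answers both questions for rectangles that lack only $n^{3/4+o(1)}$ rows of being square. Our sampler is exact in the strict sense: it uses fair random bits, halts with probability one, and gives every rectangle the same probability.

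The difficulty lies in the dominating constant. The number of ways to add a row is a permanent that depends on the earlier rows. If $k$ is proportional to $n$, a bound that is loose by a constant factor at each row already makes acceptance exponentially unlikely.

We borrow the remedy from Chan (2026), who developed it for state space models. There, each transition of a Markov proposal is twisted by an upper envelope of a backward function. The log ratio of target to proposal becomes a sum of nonpositive one-step residuals, and rejection is efficient as soon as that sum stays bounded. Our state is a regular bipartite graph, and the concavity that supplies Chan's envelopes is not available. We use two substitutes. On typical graphs, an affine function of one statistic dominates the backward function and nearly equals it. Rectangles that pass through an atypical graph are generated by a second proposal, twisted by tangent planes of the same statistic.

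There are two main results. The first is an exactly uniform sampler with polynomial expected running time for all $k\le n-C_0n^{3/4}$ (Theorems~\ref{thm:exact} and~\ref{thm:time}). We know of no earlier sampler, exact or approximate, with a proved polynomial running time for $k$ proportional to $n$. The second is that, in the same range, the number of rectangles is
\begin{equation}\label{eq:count}
N(k,n)=(n!)^k\Big(\frac{(n)_k}{n^k}\Big)^{n}\Big(\frac ns\Big)^{(n-1)/2}
\exp\Big\{-\frac k2+\frac k{3n}-\frac k{12s}+O\Big(\frac{k\sqrt n}{s^2}\Big)\Big\},
\end{equation}
where $s=n-k$ and $(n)_k=n!/s!$ (Theorem~\ref{thm:count}). The results do not reach Latin squares. The constants and the degree of the polynomial are large, and we make no claim about practical speed.

Section~\ref{s:method} builds the sampler and proves it exact, and Section~\ref{s:impl} bounds its running time. Section~\ref{s:uses} derives \eqref{eq:count} and a consequence for the untwisted row-by-row process. Section~\ref{s:related} discusses earlier methods, and Section~\ref{s:conclusion} lists what remains open. The longer proofs are in two appendices.

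\section{Exact Rejection Sampling for the Sequence of Rows}\label{s:method}

This section describes a rectangle as a path of regular graphs and explains why bounding each step separately fails. It then constructs the two proposals and combines them in Theorem~\ref{thm:exact}.

\subsection{The Framework}

Let $J$ be the $n\times n$ matrix of ones, and let $\mathcal A_t$ be the set of $n\times n$ zero-one matrices with all row and column sums equal to $t$. A Latin rectangle is a sequence $L=(M_n,M_{n-1},\dots,M_{s+1})$ of permutation matrices with disjoint supports. Its \emph{states} are
\[
A_n=J,\qquad A_{t-1}=A_t-M_t\in\mathcal A_{t-1}.
\]
Given $A_t$, the admissible next rows are the permutation matrices $M\le A_t$. There are $\per A_t\ge1$ of them.

\begin{assumption}\label{as:range}
We have $k\ge1$ and $s=n-k\ge C_0n^{3/4}$, where $C_0$ is a sufficiently large absolute constant.
\end{assumption}

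The assumption is in force throughout, and $t$ satisfies $s<t\le n$ unless stated otherwise. It implies $n>C_0^4$, so $n$ may be taken as large as needed. Constants implied by $O(\cdot)$ are absolute and do not grow with $C_0$. We write $\|\cdot\|$ for the operator norm and $\langle\cdot,\cdot\rangle$, $\|\cdot\|_F$ for the Frobenius inner product and norm.

For $t\geq s$ and $A\in\mathcal A_t$ put
\[
\beta_t=\frac1t-\frac1n,\quad B=\frac At-\frac Jn,\quad Q(A)=\tr\{(B^\top B)^2\},\quad X(A)=Q(A)-2n\beta_t^2 .
\]
For fixed $t$, $Q(A)$ is an affine function of the number of four-cycles in the bipartite graph of $A$. Call $A$ \emph{typical} if $Q(A)\le5n/t^2$. Call $L$ typical if $A_t$ is typical for all $t>s$. Otherwise, the \emph{exit time} of $L$ is the largest $t$ for which $A_t$ is atypical. It is less than $n$, because $Q(J)=0$. Errors are measured by
\[
\delta_t=\frac{n^{3/2}}{t^3},\qquad \Delta=\frac{k\sqrt n}{s^2},\qquad\text{where}\quad \sum_{t=s+1}^n\delta_t\le\Delta\le C_0^{-2}.
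\]

\subsection{Why Bounding Each Row Separately Fails}

The obvious proposal picks each row uniformly among the admissible ones. It returns $L$ with probability $1/\prod_t\per A_t$, so rejection needs an upper bound on this product. Br\'egman (1973) gives $\per A_t\le(t!)^{n/t}$, with equality for disjoint unions of complete bipartite graphs. But if $k/n$ tends to a limit in $(0,1)$, then \eqref{eq:count} and Stirling's formula show that the product of these bounds exceeds $N(k,n)$ by a factor $\exp\{\Theta(n\log n)\}$. We therefore use a bound that depends on the state, and let the proposal anticipate the effect of each row on later permanents.

\subsection{Separability and Four-Cycle Twisting}

Take any functions $\psi_t:\mathcal A_t\to\mathbb R$ with $\psi_s=0$. Define backward functions, twisted transitions and residuals by
\[
f_t(A)=\log\sum_{M\le A}\e^{\psi_{t-1}(A-M)},\quad
q_t(M\mid A)=\e^{\psi_{t-1}(A-M)-f_t(A)},\quad d_t=f_t-\psi_t,
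\]
and let $q(L)=\prod_tq_t(M_t\mid A_t)$. The following identity is the discrete form of Lemma~1 of Chan (2026).

\begin{lemma}[Separability]\label{lem:sep}
Every rectangle satisfies $1/q(L)=\exp\{\psi_n(J)+\sum_td_t(A_t)\}$.
\end{lemma}

\begin{proof}
We have $-\log q_t(M_t\mid A_t)=d_t(A_t)+\psi_t(A_t)-\psi_{t-1}(A_{t-1})$. Sum over $t$.
\end{proof}

Two estimates, proved in Appendix~\ref{app:typical}, determine the choice of $\psi_t$. The first says that the permanent of a typical state depends on little besides $X$. Put
\[
b_t=\log\frac{t^n\,n!}{n^n}+\frac{n\beta_t}2+\frac{n\beta_t^2}6-\frac{\beta_t}6 .
\]

\begin{lemma}[Permanents of typical states]\label{lem:per}
Let $A\in\mathcal A_t$ be typical. Then
\begin{enumerate}
\item[(i)] $\log\per A=b_t+\frac14X(A)+O(\delta_t)$;
\item[(ii)] $\per(J/n+uB)=n!\,n^{-n}\exp\{\frac12u^2n\beta_t+O(n/t^2)\}$ for all $u\in[0,1]$.
\end{enumerate}
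\end{lemma}

The second describes how one row changes $Q$. Up to a factor close to one, the matrix
\[
G(A)=-\frac{4t^3}{(t-1)^4}\,BB^\top B
\]
is the gradient of $Q(A-M)$ in $M$ at $M=A/t$.

\begin{lemma}[One-step change]\label{lem:step}
Let $A\in\mathcal A_t$.
\begin{enumerate}
\item[(i)] Every permutation matrix $M\le A$ satisfies
\[
Q(A-M)-Q(A)\le\langle G(A),M-A/t\rangle+8n/t^3 .
\]
\item[(ii)] Let $A$ be typical, let $M\le A$ be uniformly random, and put $\xi=\gamma\{X(A-M)-X(A)\}$ with $0\le\gamma\le t/4$. Then $|\xi|\le\frac12$, $\E\xi=O(\delta_t)$ and $\E\xi^2=O(\delta_t)$.
\end{enumerate}
\end{lemma}

Thus $X$ is almost a martingale, and each remaining row contributes $X/4$ to the logarithm of the number of completions. Accordingly, we set
\begin{equation}\label{eq:psi}
\psi_t(A)=c_t+\frac{t-s}4X(A),\qquad c_t=\sum_{j=s+1}^t(b_j+C_1\delta_j),
\end{equation}
where $C_1\ge1$ is an absolute constant, fixed before $C_0$. Note that $\psi_n(J)=c_n$.

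\begin{proposition}[Domination]\label{prop:dom}
If $C_1$ is large enough, every typical $A\in\mathcal A_t$ satisfies $-\frac32C_1\delta_t\le d_t(A)\le-\frac12C_1\delta_t$.
\end{proposition}

\begin{proof}
Take $\gamma=(t-1-s)/4$ in Lemma~\ref{lem:step}(ii). The definitions give
\begin{equation}\label{eq:resid}
d_t(A)=\log\per A+\log\E\e^{\xi}-b_t-\tfrac14X(A)-C_1\delta_t .
\end{equation}
By Lemmas~\ref{lem:per}(i) and~\ref{lem:step}(ii), this is $-C_1\delta_t+O(\delta_t)$, with an implied constant free of $C_1$.
\end{proof}

The \emph{twisted pass} starts from $A_n=J$ and treats $t=n,\dots,s+1$ in turn. It fails if $A_t$ is atypical. Otherwise it survives with probability $\e^{d_t(A_t)}$ and then draws $M_t$ from $q_t(\cdot\mid A_t)$. By Lemma~\ref{lem:sep}, it returns each typical rectangle with probability exactly $\e^{-c_n}$.

\subsection{Tangent Twisting for Atypical Rectangles}

Atypical rectangles are rare, but an exact sampler must produce them too. For these we can afford a crude row sampler, because a strong tilt toward large $Q$ more than repays its losses. The row sampler is that of Huber (2006) and Huber and Law (2008), with a simpler function $h$.

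\begin{lemma}[Weighted row sampler]\label{lem:row}
Let $W$ be an $n\times n$ matrix with entries in $[0,1]$ and row sums $r_i$. Put $h(r)=r+2+\log(1+r)$ and $U(W)=\prod_i\{h(r_i)/\e\}$. There is an $n$-step procedure that returns each permutation $\pi$ with probability $\prod_iW_{i\pi(i)}/U(W)$, and otherwise fails.
\end{lemma}

Fix $\tau$ with $s<\tau<n$. The \emph{tangent pass for $\tau$} draws $M_t$ by Lemma~\ref{lem:row} with $W_{ij}=(A_t)_{ij}\exp\{(\theta_t)_{ij}-1\}$, where
\[
\theta_t=\tau^2(\log n)^3\,G(A_t)\quad(t>\tau),\qquad\theta_t=0\quad(t\le\tau).
\]
It fails if the row sampler fails, if it meets an atypical $A_t$ with $t>\tau$, or if $A_\tau$ is typical. Let $p_\tau(L)$ be the probability that it returns $L$. This is an explicit product, which can be evaluated from $L$.

\begin{proposition}[Covering the exits]\label{prop:exit}
The tangent pass is well defined, and $p_\tau(L)\ge\e^{n-c_n}$ for every rectangle $L$ with exit time $\tau$. Such rectangles have at most $\exp(c_n-c_\tau-2n)$ distinct initial segments $(M_n,\dots,M_{\tau+1})$.
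\end{proposition}

The proofs of both statements are in Appendix~\ref{app:proofs}.

\subsection{Exactness and the Acceptance Probability}

One \emph{round} of the sampler selects each $\tau\in\{s+1,\dots,n-1\}$ with probability $n^{-3}$. With the remaining probability, $\rho=1-(k-1)n^{-3}$, it runs the twisted pass and outputs the result. If $\tau$ is selected, it runs the tangent pass for $\tau$ and outputs the result $L$ with probability
\begin{equation}\label{eq:accept}
\rho\,n^3\,\e^{-c_n}/p_\tau(L).
\end{equation}
Proposition~\ref{prop:exit} shows that \eqref{eq:accept} is at most one.

\begin{theorem}[Exactness]\label{thm:exact}
Under Assumption~\ref{as:range}, a round outputs each $k\times n$ Latin rectangle with probability exactly $\rho\,\e^{-c_n}$. The probability that it outputs a rectangle is $1-O(\Delta)$, and is at least $\frac12$.
\end{theorem}

The proof is in Appendix~\ref{app:proofs}. Repeating rounds until one succeeds gives an exactly uniform rectangle.

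\section{Implementation and Running Time}\label{s:impl}

The survival probability $\e^{d_t}$ contains a permanent, which we cannot evaluate. This section shows how to toss a coin with that bias nonetheless, and then states the algorithm.

\subsection{Tools}

We count bit operations. Call a probability \emph{explicit} if it can be evaluated to $b$ bits in time polynomial in $n$ and $b$. A coin with an explicit bias is tossed exactly, in expected polynomial time, by revealing the digits of a uniform variable until the comparison is decided. All probabilities in the tangent pass and in \eqref{eq:accept} are explicit, and typicality is a comparison of rational numbers. We also use two known results.

\begin{enumerate}
\item[(T1)] Given a bipartite graph that has a perfect matching, an exactly uniform perfect matching can be drawn in expected time polynomial in the size of the graph. This is due to G\"obel, Liu, Manurangsi and Pappik (2024), building on Jerrum, Sinclair and Vigoda (2004).
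\item[(T2)] Given $C>1$, $\varepsilon\in(0,1)$ and a coin of unknown bias $p\le(1-\varepsilon)/C$, a coin of bias $Cp$ can be simulated with at most $9.5\,C/\varepsilon$ tosses on average (Huber, 2016). The auxiliary work consists of drawing geometric and Bernoulli variables with known parameters, and has expected cost polynomial in $n$ for the values of $C$ and $\varepsilon$ used below.
\end{enumerate}

\subsection{The Survival Coin}

We move from $J$ to $A$ through a sequence of weighted matrices. Each ratio of successive permanents is the bias of a coin that (T1) can toss. The product of these ratios is exponentially small, but Lemma~\ref{lem:per}(ii) locates every partial product to within a factor close to one. So (T2) can rescale the product as it is assembled.

\begin{lemma}[Exact twisted step]\label{lem:coin}
For typical $A\in\mathcal A_t$, a coin of bias $\e^{d_t(A)}$ and a draw from $q_t(\cdot\mid A)$ can both be produced in expected time polynomial in $n$.
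\end{lemma}

The proof is in Appendix~\ref{app:proofs}.

\subsection{The Algorithm}

\noindent\textbf{Algorithm 1.} Uniform generation of a $k\times n$ Latin rectangle.
\begin{enumerate}
\item \emph{Branch.} Select each $\tau\in\{s+1,\dots,n-1\}$ with probability $n^{-3}$. If some $\tau$ is selected, go to step 3.
\item \emph{Twisted pass.} For $t=n,\dots,s+1$, check that $A_t$ is typical, toss the survival coin, and draw $M_t$, using Lemma~\ref{lem:coin}. On any failure, return to step 1. Otherwise output $L$ and stop.
\item \emph{Tangent pass.} Run the tangent pass for $\tau$. If it returns $L$, output $L$ and stop with probability \eqref{eq:accept}. In all other cases, return to step 1.
\end{enumerate}

\begin{theorem}[Running time]\label{thm:time}
Under Assumption~\ref{as:range}, Algorithm~1 outputs an exactly uniform $k\times n$ Latin rectangle in expected time bounded by a fixed polynomial in $n$.
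\end{theorem}

\begin{proof}
Rounds are independent, and each has polynomial expected cost by Lemmas~\ref{lem:row} and~\ref{lem:coin}. By Theorem~\ref{thm:exact}, the output is uniform and the expected number of rounds is at most two. Wald's identity gives the time bound.
\end{proof}

\section{Uses Beyond Exact Generation}\label{s:uses}

\subsection{Counting Latin Rectangles}

A round succeeds with probability $\rho N(k,n)\e^{-c_n}$. Hence the frequency of success in $O(\varepsilon^{-2})$ rounds estimates $N(k,n)$ to relative error $\varepsilon$, with probability at least $3/4$. Since the success probability is $1-O(\Delta)$, the constant $\e^{c_n}$ is itself an estimate.

\begin{theorem}[Asymptotic enumeration]\label{thm:count}
Formula \eqref{eq:count} holds uniformly under Assumption~\ref{as:range}. In particular, it is an asymptotic formula whenever $(n-k)/n^{3/4}\to\infty$.
\end{theorem}

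The proof is in Appendix~\ref{app:proofs}. The Godsil--McKay expression is $(n!)^k\{(n)_k/n^k\}^n(n/s)^{n/2}\e^{-k/2}$. With $x=k/n$, formula \eqref{eq:count} multiplies it by
\[
(1-x)^{1/2}\exp\Big\{\frac x3-\frac x{12(1-x)}\Big\}\le\e^{-x/4}.
\]
So, when $(n-k)/n^{3/4}\to\infty$, their expression is asymptotically correct if and only if $k=o(n)$. The correction is visible even far outside the range of the theorem. At $n=10$ and $k=5$, the main term of \eqref{eq:count} is $0.99$ times the exact count of McKay and Rogoyski (1995), while the uncorrected expression is $1.29$ times that count.

\subsection{The Untwisted Process}

The exact sampler also measures the bias of the obvious one.

\begin{corollary}\label{cor:greedy}
Under Assumption~\ref{as:range}, choose each row uniformly among those compatible with the earlier rows. The resulting rectangle is within total variation distance $O(\sqrt\Delta)$ of uniform.
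\end{corollary}

The proof is in Appendix~\ref{app:proofs}. For $k\le(1-\varepsilon)n$ with $\varepsilon$ fixed, the distance is $O_\varepsilon(n^{-1/4})$.

\section{Relation to Existing Methods}\label{s:related}

McKay and Wormald (1991) start from independent rows and remove the conflicts by switchings, which requires that conflicts be sparse. The Markov chain of Jacobson and Matthews (1996) applies to Latin squares, but we know of no polynomial bound on its mixing time. DeSalvo (2017) samples squares exactly without a polynomial time guarantee. Exact polynomial-time samplers are now available for contingency tables and for graphs with arbitrary degrees (OpenAI, 2026a,b). A Latin rectangle is a three-way array and is not covered by those results.

Godsil and McKay (1990) also count row by row, and they showed that the number of extensions depends on the state mainly through its four-cycles. Timashov (2002) proposed conjectural formulas for large $k$. Lemma~\ref{lem:per} is related to the determinantal approximation of McCullagh (2014) for dense doubly stochastic matrices. Its proof follows a plan used by Eberhard, Manners and Mrazovi\'c (2023) for transversals: expand the low-degree terms over connected graphs, and bound the others by an operator norm. Here we need the second-order term, with an error that can be summed over the rows, at densities down to order $n^{-1/4}$.

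Twisted transitions are standard in sequential Monte Carlo (Whiteley and Lee, 2014). Their use with one-sided envelopes to obtain a known rejection constant is taken from Chan (2026), and mixing in a second proposal for safety goes back to Hesterberg (1995). Playing a large deviation bound against the gap between upper and lower bounds on permanents is a familiar device for random Latin squares; see McKay and Wanless (1999). Proposition~\ref{prop:exit} turns a bound of that kind into a sampler.

\section{Concluding Remarks and Future Research}\label{s:conclusion}

One statistic controls the number of completions of a typical Latin rectangle until about $n^{3/4}$ rows remain. Twisting by it gives both an exact sampler and an asymptotic count.

The exponent $3/4$ reflects the fact that we bound six-cycles by means of four-cycles. Twisting by longer cycles as well may lower it. Latin squares appear to need a further idea, because the last states are sparse and the expansion of Lemma~\ref{lem:per} no longer applies to them. Replacing Lemma~\ref{lem:coin} by a direct construction would be the first step toward a practical algorithm.

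\section*{References}
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}\small
\item Br\'egman, L.~M. (1973): ``Some properties of nonnegative matrices and their permanents,'' \emph{Soviet Math. Dokl.}, 14, 945--949.
\item Chan, J.~C.~C. (2026): ``Exact rejection sampling for non-Gaussian state space models,'' arXiv preprint, August 2026.
\item DeSalvo, S. (2017): ``Exact sampling algorithms for Latin squares and Sudoku matrices via probabilistic divide-and-conquer,'' \emph{Algorithmica}, 79, 742--762.
\item Eberhard, S., F. Manners, and R. Mrazovi\'c (2023): ``Transversals in quasirandom latin squares,'' \emph{Proc. London Math. Soc.}, 127, 84--115.
\item Erd\H os, P., and I. Kaplansky (1946): ``The asymptotic number of Latin rectangles,'' \emph{Amer. J. Math.}, 68, 230--236.
\item G\"obel, A., J. Liu, P. Manurangsi, and M. Pappik (2024): ``Perfect sampling from rapid mixing,'' arXiv:2410.00882.
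\item Godsil, C.~D., and B.~D. McKay (1990): ``Asymptotic enumeration of Latin rectangles,'' \emph{J. Combin. Theory B}, 48, 19--44.
\item Hesterberg, T. (1995): ``Weighted average importance sampling and defensive mixture distributions,'' \emph{Technometrics}, 37, 185--194.
\item Huber, M. (2006): ``Exact sampling from perfect matchings of dense regular bipartite graphs,'' \emph{Algorithmica}, 44, 183--193.
\item Huber, M. (2016): ``Nearly optimal Bernoulli factories for linear functions,'' \emph{Combin. Probab. Comput.}, 25, 577--591.
\item Huber, M., and J. Law (2008): ``Fast approximation of the permanent for very dense problems,'' \emph{Proc. SODA}, 681--689.
\item Jacobson, M.~T., and P. Matthews (1996): ``Generating uniformly distributed random Latin squares,'' \emph{J. Combin. Des.}, 4, 405--437.
\item Jerrum, M., A. Sinclair, and E. Vigoda (2004): ``A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries,'' \emph{J. ACM}, 51, 671--697.
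\item McCullagh, P. (2014): ``An asymptotic approximation for the permanent of a doubly stochastic matrix,'' \emph{J. Stat. Comput. Simul.}, 84, 404--414.
\item McKay, B.~D., and E. Rogoyski (1995): ``Latin squares of order 10,'' \emph{Electron. J. Combin.}, 2, N3.
\item McKay, B.~D., and I.~M. Wanless (1999): ``Most Latin squares have many subsquares,'' \emph{J. Combin. Theory A}, 86, 323--347.
\item McKay, B.~D., and N.~C. Wormald (1991): ``Uniform generation of random Latin rectangles,'' \emph{J. Combin. Math. Combin. Comput.}, 9, 179--186.
\item OpenAI (2026a): ``Exact uniform sampling of contingency tables with arbitrary margins,'' preprint, github.com/openai/math.
\item OpenAI (2026b): ``Polynomial mixing of the switch chain for every graphical degree sequence,'' preprint, github.com/openai/math.
\item Stein, C. (1978): ``Asymptotic evaluation of the number of Latin rectangles,'' \emph{J. Combin. Theory A}, 25, 38--49.
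\item Timashov, A.~N. (2002): ``On permanents of random doubly stochastic matrices and asymptotic estimates of the numbers of Latin rectangles and Latin squares,'' \emph{Discrete Math. Appl.}, 12, 431--452.
\item Whiteley, N., and A. Lee (2014): ``Twisted particle filters,'' \emph{Ann. Statist.}, 42, 115--141.
\item Wormald, N. (2018): ``Asymptotic enumeration of graphs with given degree sequence,'' \emph{Proc. International Congress of Mathematicians}, Rio de Janeiro.
\item Yamamoto, K. (1951): ``On the asymptotic number of Latin rectangles,'' \emph{Japan. J. Math.}, 21, 113--119.
\end{list}

\appendix

\section{Proofs}\label{app:proofs}

Both appendices use the following facts. For $A\in\mathcal A_t$, the entries of $B$ are $\beta_t$ on the support of $A$ and $-1/n$ elsewhere, so they are at most $1/t$ in absolute value. Every row and column of $B$ has sum zero, $\ell_1$ norm at most $2$, and squared Euclidean norm $\beta_t\le1/t$. Also $\|B\|\le1$, so $Q(A)\le\|B\|_F^2\le n/t$.

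Put $\eta=(5n/t^2)^{1/4}$ and $K=BB^\top B$. Assumption~\ref{as:range} gives $\eta\le n^{-1/8}$ and $\eta\sqrt{n/t}\le1$. If $A$ is typical, then
\begin{equation}\label{eq:K}
\|B\|\le\eta,\qquad \max_{i,j}|K_{ij}|\le\eta/t,\qquad \|K\|_F^2\le\eta^2Q(A)=O(\delta_t).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:row}]
For $r\ge0$ and $a\in[0,1]$,
\[
h(r+a)\ge h(r)+a+\frac a{r+2}\ge h(r)+a+\frac{a^2}{h(r)}\ge h(r)\,\e^{a/h(r)} .
\]
Let $a_i$ be the entries of the first column of $W$, and let $W^{(i)}$ be $W$ without that column and without row $i$. With $y=\sum_ia_i/h(r_i-a_i)$, the inequality above gives
\[
\sum_i\frac{a_iU(W^{(i)})}{U(W)}=\e\,y\prod_l\frac{h(r_l-a_l)}{h(r_l)}\le y\,\e^{1-y}\le1 .
\]
Match the first column to row $i$ with probability $a_iU(W^{(i)})/U(W)$, fail with the remaining probability, and recurse on $W^{(i)}$. The empty matrix has $U=1$, so the probabilities telescope to the stated value.
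\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exit}]
For $t>\tau$ the pass continues only from typical states. By \eqref{eq:K}, the entries of $\theta_t$ are then $O(\eta\log^3n)$, hence at most one in absolute value. So $W$ has entries in $[0,1]$. Also by \eqref{eq:K},
\begin{equation}\label{eq:theta}
\sum_{t>\tau}\frac{\|\theta_t\|_F^2}t=O\Big(\tau^4\log^6n\sum_{t>\tau}\frac{n^{3/2}}{t^6}\Big)=O\Big(\frac{n^{3/2}\log^6n}\tau\Big)=O(n).
\end{equation}

Consider one step, and drop the subscript $t$ on $A$, $M$ and $\theta$. The row sums of $W$ lie in $[t/\e^2,n]$, so $h(r_i)\le r_i\exp\{O(t^{-1}\log n)\}$. Since $\e^z\le1+z+z^2$ for $|z|\le1$,
\[
r_i\le\frac t\e\exp\Big\{\frac1t\sum_jA_{ij}(\theta_{ij}+\theta_{ij}^2)\Big\}.
\]
Moreover $b_t\ge n\log(t/\e)$. Lemma~\ref{lem:row} therefore returns any given $M\le A$ with probability at least
\begin{equation}\label{eq:onestep}
\exp\Big\{-b_t+\langle\theta,M-A/t\rangle-\frac{\|\theta\|_F^2}t-O\Big(\frac{n\log n}t\Big)\Big\}.
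\end{equation}

Now let $L$ have exit time $\tau$. Summing Lemma~\ref{lem:step}(i) over $t>\tau$ gives
\[
\frac{5n}{\tau^2}<Q(A_\tau)\le\sum_{t>\tau}\langle G(A_t),M_t-A_t/t\rangle+\frac{4n}{\tau^2}.
\]
Hence $\sum_{t>\tau}\langle\theta_t,M_t-A_t/t\rangle\ge n\log^3n$. By \eqref{eq:theta} and \eqref{eq:onestep}, the pass produces the initial segment of $L$ with probability at least
\[
\exp\Big\{-\sum_{t>\tau}b_t+n\log^3n-O(n\log^2n)\Big\}\ge\exp(c_\tau-c_n+2n).
\]
These probabilities sum to at most one, which bounds the number of segments. Including the steps with $t\le\tau$ in the same product gives
\[
p_\tau(L)\ge\exp\{-c_n+n\log^3n-O(n\log^2n)\}\ge\e^{n-c_n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
A typical rectangle can come only from the twisted pass, so it is output with probability $\rho\,\e^{-c_n}$. A rectangle with exit time $\tau$ can come only from the tangent pass for $\tau$. It is output with probability $n^{-3}p_\tau(L)$ times \eqref{eq:accept}, which is again $\rho\,\e^{-c_n}$.

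The twisted pass can fail in two ways. By Proposition~\ref{prop:dom}, it loses a survival toss with probability at most $\frac32C_1\Delta$. It follows a given initial segment with exit time $\tau$ with probability $\exp\{\psi_\tau(A_\tau)-c_n\}$, by the telescoping in Lemma~\ref{lem:sep}. Since $X(A_\tau)\le n/\tau$, we have $\psi_\tau(A_\tau)\le c_\tau+n/4$. Every segment extends to a rectangle, so Proposition~\ref{prop:exit} counts all of them, and the pass meets an atypical state with probability at most $n\e^{-n}$.

Both $n\e^{-n}$ and $1-\rho$ are at most $\Delta$. A round thus fails with probability at most $(\frac32C_1+2)\Delta$, which is below $\frac12$ when $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coin}]
\emph{Step 1: weighted matchings.} Replace an edge of integer weight $w$ by $w$ internally disjoint paths of length three. Each perfect matching of the weighted graph then corresponds to as many perfect matchings of the new graph as the product of its weights. So (T1) also samples perfect matchings with polynomially bounded integer weights.

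\emph{Step 2: a coin for the permanent.} For $y\in[0,1]$ let $Z(y)=\per\{A+y(J-A)\}$. Put $\lambda=(1-y)t+yn$ and $u=(1-y)t/\lambda$. Then $A+y(J-A)=\lambda(J/n+uB)$, and Lemma~\ref{lem:per}(ii) gives
\[
Z(y)=\{1+O(n/t^2)\}\widehat Z(y),\qquad \widehat Z(y)=\lambda^n\,n!\,n^{-n}\,\e^{u^2n\beta_t/2}.
\]
Note that $Z(1)=\widehat Z(1)=n!$. Since $|du/dy|=tn/\lambda^2\le n/t$, the derivative of $\log\widehat Z$ is at most $2n^2/t$ in absolute value.

Let $R$ be the least power of two with $R\ge n^2$. Put $y_i=1-i/R$, $Z_i=Z(y_i)$ and $\widehat Z_i=\widehat Z(y_i)$. For $0\le a<b\le R$ define
\[
p_{a,b}=\frac14\cdot\frac{Z_b/\widehat Z_b}{Z_a/\widehat Z_a}\le\frac12 .
\]
Let $\nu(M)$ be the number of entries of $M$ outside the support of $A$. Use Step 1 to draw a permutation matrix $M$ with probability proportional to $y_i^{\nu(M)}$, and then toss a coin of bias $(y_{i+1}/y_i)^{\nu(M)}$. The result has bias $Z_{i+1}/Z_i$. Combining it with an independent coin of explicit bias $\widehat Z_i/(4\widehat Z_{i+1})\le1$ gives a coin of bias $p_{i,i+1}$.

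If $c$ is the midpoint of a dyadic interval $[a,b]$, then $p_{a,b}=4p_{a,c}p_{c,b}$. By (T2) with $C=4$ and $\varepsilon=\frac12$, one toss for $[a,b]$ needs on average at most $76$ tosses for each half. The recursion has depth $\log_2R$. By Wald's identity, a coin of bias $p_{0,R}=\per A/(4\widehat Z_R)$ costs $O(152^{\log_2R})$ basic tosses on average, which is polynomial in $n$.

\emph{Step 3: the survival coin and the draw.} Let $\xi$ be as in \eqref{eq:resid}. Draw a uniform $M\le A$ by (T1) and accept it with probability $\e^\xi/2\in[\frac14,1]$. Acceptance has probability $p'=\E\e^\xi/2$, and an accepted $M$ has law $q_t(\cdot\mid A)$. This provides the draw.

By \eqref{eq:resid}, $\e^{d_t(A)}=\Lambda\,p_{0,R}\,p'$, where
\[
\Lambda=8\widehat Z_R\exp\{-b_t-\tfrac14X(A)-C_1\delta_t\}\le8\exp\{O(n/t^2)\}\le9
\]
is explicit. Three independent coins, of biases $\Lambda/9$, $p_{0,R}$ and $p'$, thus give a coin of bias $\e^{d_t(A)}/9$. Proposition~\ref{prop:dom} gives $\e^{d_t(A)}\le1-n^{-2}$, because $\delta_t\ge n^{-3/2}$. Apply (T2) with $C=9$ and $\varepsilon=n^{-2}$.
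\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Theorem~\ref{thm:exact} gives $\rho N(k,n)\e^{-c_n}=1-O(\Delta)$, so $\log N(k,n)=\sum_tb_t+O(\Delta)$. The first terms of the $b_t$ sum to the logarithm of $(n!)^k\{(n)_k/n^k\}^n$. The Euler--Maclaurin formula gives, with errors $O(k/s^2)$,
\begin{gather*}
\sum_tn\beta_t=n\log\frac ns-k-\frac k{2s},\qquad
\sum_tn\beta_t^2=\frac ks-2\log\frac ns+\frac kn,\\
\sum_t\beta_t=\log\frac ns-\frac kn .
\end{gather*}
Adding these with weights $\frac12$, $\frac16$ and $-\frac16$ yields \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:greedy}]
Let $q^0$ be the law of the untwisted process. Let $\hat q$ be the law of the process that uses $q_t$ at typical states and the uniform choice at other states. At a typical state, the Kullback--Leibler divergence of the uniform choice from $q_t$ is $\log\E\e^\xi-\E\xi=O(\delta_t)$. The chain rule and Pinsker's inequality put $q^0$ within $O(\sqrt\Delta)$ of $\hat q$ in total variation.

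Both $\hat q$ and the uniform law give each typical rectangle probability at least $\rho\,\e^{-c_n}$, by Lemma~\ref{lem:sep}, Proposition~\ref{prop:dom} and Theorem~\ref{thm:exact}. This common mass totals $1-O(\Delta)$ by the proof of Theorem~\ref{thm:exact}. So the two laws are within $O(\Delta)$ of each other.
\end{proof}

\section{Estimates for Typical States}\label{app:typical}

This appendix proves Lemmas~\ref{lem:per} and~\ref{lem:step}, using only the facts listed at the start of Appendix~\ref{app:proofs}. We write $\beta=\beta_t$ and $\Pi=I-J/n$.

\subsection*{The Permanent}

\begin{proof}[Proof of Lemma~\ref{lem:per}]
For any matrix $Y$, let $\mu_j(Y)$ be the sum of the permanents of its $j\times j$ submatrices, and put $\omega_j=n^j/(n)_j$. Then
\begin{equation}\label{eq:expand}
\frac{n^n}{n!}\per(J/n+Y)=\sum_{j=0}^n\omega_j\,\mu_j(Y).
\end{equation}
We take $Y=uB$ and split the sum at $j_*=\lfloor ct\rfloor$, where $c>0$ is a small absolute constant fixed in Step 2.

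\emph{Step 1: large $j$.} Let $\chi$ be the indicator of the tuples in $\{1,\dots,n\}^j$ with distinct entries. Then $j!\,\mu_j(Y)=\langle\chi,Y^{\otimes j}\chi\rangle$. Since $B=\Pi B\Pi$ and $\Pi$ is an orthogonal projection, $\mu_j(\Pi)\ge0$ and $|\mu_j(uB)|\le\eta^j\mu_j(\Pi)$. For $0\le z\le\frac12$, apply \eqref{eq:expand} to $Y=z\Pi$ and expand the permanent of $(1-z)J/n+zI$ along its diagonal:
\[
\sum_j\omega_j\mu_j(\Pi)z^j=\sum_{l=0}^n\frac{(zn)^l(1-z)^{n-l}}{l!}\le(1-z)^n\e^{zn/(1-z)}\le\e^{2nz^2}.
\]
Taking $z=2\eta$ gives $\omega_j|\mu_j(uB)|\le2^{-j}\e^{8n\eta^2}$. Now $8n\eta^2\le18t/C_0^2$. For large $C_0$, the terms with $j>j_*$ therefore contribute $O(\e^{-ct/2})$ to \eqref{eq:expand}.

\emph{Step 2: connected graphs.} The indicator that $i_1,\dots,i_j$ are distinct is the sum of $\sgn\sigma$ over those $\sigma\in S_j$ on whose cycles the tuple is constant. Apply this to both the row and the column indices in $\mu_j(B)$.

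A pair $(\sigma,\pi)\in S_m^2$ defines a bipartite multigraph $H$ with $m$ edges. Its row vertices are the cycles of $\sigma$, its column vertices are the cycles of $\pi$, and each element of $\{1,\dots,m\}$ joins the two cycles that contain it. Let $w(H)$ be the sum, over all assignments of indices in $\{1,\dots,n\}$ to the vertices, of the product of the entries of $B$ along the edges. The exponential formula gives the identity of formal power series
\[
\sum_j\mu_j(B)z^j=\exp\Big(\sum_ma_mz^m\Big),\qquad
a_m=\frac1{m!}\sum_{(\sigma,\pi):\,H\text{ connected}}\sgn(\sigma\pi)\,w(H).
\]
A vertex of degree one makes $w(H)=0$. So we may assume that all degrees are at least two, and then $H$ has $m-r$ vertices for some $r\ge0$.

At most $m!\,2^m/v!$ permutations in $S_m$ have $v$ cycles, as one sees by evaluating $\{-\log(1-z)\}^v/v!$ at $z=\frac12$. Hence the number of pairs with given $m$ and $r$, divided by $m!$, is at most
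\begin{equation}\label{eq:pairs}
8^m\,m!/(m-r)!\le16^m\,r!\,.
\end{equation}

Summing over the interior of a path with $l$ edges produces an alternating product $P_l$ of $l$ factors $B$ and $B^\top$. It satisfies $\|P_l\|\le\eta^l$, its rows and columns have Euclidean norm at most $\eta^{l-1}/\sqrt t$, and its entries are at most $\eta^{(l-2)_+}/t$ in absolute value. Because $\eta\sqrt{n/t}\le1$, its rows and columns have $\ell_1$ norm at most $2\eta^{(l-2)_+}$. We distinguish three cases.

If $r\ge2$, suppress the vertices of degree two. The resulting multigraph has at most $2r$ vertices and at most $3r$ edges. Use the $\ell_1$ bound on the edges of a spanning tree and the entry bound on the other $r+1$ edges. This gives
\[
|w(H)|\le n\,4^r\,t^{-r-1}\eta^{(m-6r)_+}.
\]
By \eqref{eq:pairs}, these graphs contribute at most $O(n/t)\sum_{2\le r\le j_*}r!\,(C/t)^r$ to $\sum_{m\le j_*}|a_m|4^m$, for an absolute $C\ge1$. With $c=1/(2C)$, this is $O(n/t^3)$.

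If $r=0$, then $H$ is a cycle, and $|w(H)|\le Q(A)\eta^{m-4}$ for $m\ge4$.

If $r=1$, then $H$ has one of three shapes.
\begin{itemize}
\item Two cycles share a vertex. The entry bound gives $|w(H)|\le(n/t^2)\eta^{m-4}$.
\item Two cycles are joined by a path. The entry bound on the cycles and the operator norm on the path give the same estimate. If $m=5$, both cycles are double edges. They contribute the constant $\beta$, so $w(H)=0$.
\item Three paths, with lengths of equal parity, join two vertices. Use the entry bound on a shortest path and the Frobenius norm on the other two. This gives the same estimate again, improved to $(n/t^2)\eta^{m-3}$ if the shortest path is a single edge, as it is when $m=5$.
\end{itemize}
So every graph with $r\le1$ and $m\ge5$ has $|w(H)|\le5(n/t^2)\eta^{\max(m-4,2)}$. By \eqref{eq:pairs}, these graphs contribute $O(\eta^2n/t^2)=O(\delta_t)$. Altogether,
\begin{equation}\label{eq:rest}
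\sum_{5\le m\le j_*}|a_m|4^m=O(\delta_t).
\end{equation}

The first coefficients are computed directly. We have $a_1=0$. For $m=2$ there is one pair, giving a double edge, and for $m=3$ there are four, giving a triple edge. For $m=4$, six pairs give a four-cycle, $36$ pairs of negative sign give two double edges sharing a vertex, and the rest give a quadruple edge. Using $\sum B_{ij}^2=n\beta$ and $\sum B_{ij}^3=n\beta(\beta-1/n)$,
\begin{equation}\label{eq:first}
a_2=\frac{n\beta}2,\qquad a_3=\frac{2n\beta^2}3-\frac{2\beta}3,\qquad a_4=\frac{Q(A)}4-\frac{3n\beta^2}2+O\Big(\frac n{t^3}\Big).
\end{equation}

\emph{Step 3: small $j$.} Put $a=u^2a_2\le n/(2t)$ and $g(z)=\sum_{3\le m\le j_*}a_mu^mz^m$, and write $\e^{g(z)}=\sum_ig_iz^i$. By \eqref{eq:rest} and \eqref{eq:first}, $g_0=1$ and $\sum_{i\ge1}|g_i|4^i=O(n/t^2)$. For $j\le j_*$, $\mu_j(uB)$ is the coefficient of $z^j$ in $\e^{az^2+g(z)}$. So, if $V$ is Poisson with mean $a$,
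\[
\sum_{j\le j_*}\omega_j\mu_j(uB)=\e^a\sum_ig_i\,\E\,\tilde\omega_{i+2V},
\]
where $\tilde\omega_j=\omega_j$ for $j\le j_*$ and $\tilde\omega_j=0$ otherwise. For all $j\ge0$,
\[
\tilde\omega_j=1+\frac{j(j-1)}{2n}+O\Big(\frac{j^4\e^{jt/n}}{n^2}\Big).
\]
For $j\le j_*$ this follows by expanding $\log\omega_j$, and for $j>j_*$ it holds because $j_*\ge\sqrt n$.

Now $\E\e^{4Vt/n}=O(1)$ and $\E(i+2V)^8=O\{(1+i)^8(n/t)^8\}$. By the Cauchy--Schwarz inequality, the error term has expectation $O(4^in^2/t^4)$ at $j=i+2V$. Therefore
\[
\E\,\tilde\omega_{2V}=1+\frac{2a^2+a}n+O\Big(\frac{n^2}{t^4}\Big),\qquad
\E\,\tilde\omega_{i+2V}=1+O\Big(\frac{4^in}{t^2}\Big).
\]
Also $\sum_{i\ge1}g_i=g(1)+O(n^2/t^4)$. Adding the contribution from Step 1 and taking logarithms,
\[
\log\Big\{\frac{n^n}{n!}\per(J/n+uB)\Big\}=a+\frac{2a^2+a}n+g(1)+O\Big(\frac{n^2}{t^4}\Big).
\]
This proves (ii). For (i), set $u=1$ and note that $n^2/t^4\le\delta_t$. By \eqref{eq:rest} and \eqref{eq:first}, the right side equals
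\[
\frac{n\beta}2-\frac{n\beta^2}3-\frac\beta6+\frac{Q(A)}4+O(\delta_t).
\]
Substitute $Q(A)=X(A)+2n\beta^2$ and $A=t(J/n+B)$.
\end{proof}

\subsection*{The Effect of One Row}

We identify $A$ and $M$ with their sets of edges.

\begin{lemma}[Edge probabilities]\label{lem:marg}
Let $A\in\mathcal A_t$ be typical and let $M\le A$ be uniformly random. For vertex-disjoint edges $e,e'$ of $A$,
\[
\Pr(e\in M)=t^{-1}+O(t^{-2}),\qquad\Pr(e,e'\in M)=t^{-2}+O(t^{-3}).
\]
\end{lemma}

\begin{proof}
Given $M$, form the digraph on the rows with adjacency matrix $D=AM^\top$. It has an arc $a\to b$ when row $a$ is adjacent to the column matched to row $b$. All its in-degrees and out-degrees are $t$, so $(D^l)_{ab}\le t^{l-1}$ for $l\ge1$. Since $D/t=J/n+BM^\top$, for $l\ge10$ we have
\begin{equation}\label{eq:walks}
(D^l)_{ab}=t^l\{n^{-1}+O(\eta^{l-2}/t)\}=(t^l/n)\{1+O(1/t)\}.
\end{equation}

Take $l\in\{30,31\}$. We claim that only $O(t^{l-1}/n)$ of the walks of length $l$ from $a$ to $b$ visit a prescribed row at an interior position, or visit the same row at two interior positions. In the first case the walk splits into two segments. Apply \eqref{eq:walks} to the longer one and the degree bound to the other. In the second case it splits into three segments, the middle one closed, and one of them has length at least $10$. If that is the middle one, apply \eqref{eq:walks} to it and the degree bound to the concatenation of the other two. Otherwise apply \eqref{eq:walks} to the long outer segment and the degree bound to the middle one, and sum freely over the third. This proves the claim. Hence there are $(t^l/n)\{1+O(1/t)\}$ simple paths of length $l$ from $a$ to $b$ (simple cycles, if $a=b$) that avoid any one other given row.

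Let $e=(i,j)$, and let $F$ be empty or $\{e'\}$. Count the pairs $(M,M')$ of perfect matchings containing $F$, with $e\in M$ and $e\notin M'$, that differ on a single alternating cycle through $31$ rows. Given $M$, these correspond to the cycles of length $31$ through $i$ in the digraph of $M$ that avoid the row of $F$. Given $M'$, they correspond to the paths of length $30$ in the digraph of $M'$ that run from the row matched to $j$ to the row $i$ and avoid the row of $F$. The two counts are $t^{31}/n$ and $t^{30}/n$, up to factors $1+O(1/t)$. Thus $\Pr(e\in M\mid F\subseteq M)=t^{-1}\{1+O(1/t)\}$, and both statements follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $B_1$ be the matrix $B$ of the state $A-M$. Then $(t-1)B_1=tB-(M-J/n)$, so
\[
(t-1)^2B_1^\top B_1=t^2B^\top B-t(B^\top M+M^\top B)+\Pi .
\]
Put $Y=\langle K,M-A/t\rangle$ and $T=\tr\{(B^\top M)^2\}$. We have $\langle K,A/t\rangle=Q(A)$ and $\tr(B^\top M)=\|B^\top M\|_F^2=n\beta$. Squaring the last display and taking traces gives the exact identity
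\begin{multline}\label{eq:identity}
(t-1)^4\{Q(A-M)-Q(A)\}=-4t^3Y+2t^2T+4t(t-1)n\beta\\+n-1-(6t^2-4t+1)Q(A).
\end{multline}
Since $|T|\le n\beta\le n/t$, the terms after the first total at most $7nt$. This proves (i).

Now let $A$ be typical. Since $2n\beta_{t-1}^2-2n\beta_t^2=4n\beta/t^2+O(n/t^4)$, identity \eqref{eq:identity} gives
\begin{equation}\label{eq:xi}
\xi=\frac{\gamma}{(t-1)^4}\,(-4t^3Y+2t^2T)+O(n/t^3).
\end{equation}
The coefficient of $Y$ is $O(1)$, and that of $T$ is $O(1/t)$. The sum of the singular values of $K$ is at most $\{n\beta\,Q(A)\}^{1/2}$, so $|Y|=O(n/t^{3/2})$. Hence $|\xi|=O(n^{-1/8})\le\frac12$.

Write $Y=\sum_{e\in A}K_e(M_e-1/t)$, and note that $\sum_{e\in A}|K_e|\le\sqrt{nt}\,\|K\|_F$. Lemma~\ref{lem:marg} and \eqref{eq:K} give $\E Y=O(t^{-2}\sqrt{nt\,\delta_t})=O(\delta_t)$. The expectation of $(M_e-1/t)(M_{e'}-1/t)$ is $O(1/t)$ if $e=e'$, is $O(t^{-2})$ if the edges share one vertex, and is $O(t^{-3})$ if they are disjoint. Therefore
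\[
\E Y^2=O(1/t+n/t^2)\,\|K\|_F^2=O(\delta_t).
\]

Finally, $T$ is the sum of $B_{ij'}B_{i'j}$ over all ordered pairs of edges $(i,j)$ and $(i',j')$ of $M$. Equal edges contribute $n\beta^2$. For distinct edges, replace the probability in Lemma~\ref{lem:marg} by $t^{-2}$. The error is
\[
O(t^{-3})\sum_{i,j'}|B_{ij'}|\sum_{i',j}A_{ij}A_{i'j'}|B_{i'j}|=O(t^{-3}\cdot2n\cdot2t)=O(n/t^2).
\]
With weight $t^{-2}$, the sum over all ordered pairs of edges of $A$ is $\tr\{(B^\top A/t)^2\}=Q(A)$, and the pairs that share a vertex account for $O(n\beta^2)$ of it. Thus $\E T=O(n/t^2)$. Inserting these bounds and $T^2\le n^2/t^2$ into \eqref{eq:xi} gives $\E\xi=O(\delta_t)$ and $\E\xi^2=O(\delta_t+n^2/t^4)=O(\delta_t)$.
\end{proof}

\end{document}
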